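\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\bbP{\mathbb{P}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\Qb{\bar{Q}}
\def\Id{\mathsf{Id}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\newcommand{\step}[1]{\smallskip\noindent{\sl #1}}
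\newcommand{\Part}[1]{\medskip\begin{center}{\bf #1}\end{center}}

\begin{document}

\title[Minimal sets of slow automorphisms]{Slow automorphisms of projective manifolds:\\ minimal sets and equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Ratner's theorems for all zero entropy automorphisms of complex projective manifolds. Every minimal set is a finite union of real analytic nilmanifolds of step at most $2$, on which an iterate acts by unipotent affine maps, and every orbit is asymptotic to an orbit in such a set. This classifies the invariant measures, shows that all orbits equidistribute, and gives Sarnak's M\"obius disjointness conjecture for these maps. The main step is a classification of zero entropy automorphisms with a Zariski dense orbit.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Zero entropy}
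Let $f$ be an automorphism of a complex projective manifold $X$. By the theorems of Gromov and Yomdin, its topological entropy vanishes exactly when the eigenvalues of $f^*$ on $H^*(X;\C)$ are roots of unity. Cantat and Paris-Romaskevich \cite{CPR} studied the dynamics of these maps. They bounded the polynomial entropy, analyzed the case of surfaces, and showed that automorphisms are more rigid than real analytic diffeomorphisms. Here we determine the asymptotic behavior of every orbit, in every dimension.

\subsection{Minimal sets and equidistribution}
A {\bf nilmanifold} is a compact quotient of a simply connected nilpotent Lie group $\mathcal N$ by a discrete subgroup; its {\bf step} is the nilpotency class of $\mathcal N$. The Lie algebra $\mathfrak n$ of $\mathcal N$ acts on it by vector fields. A diffeomorphism is {\bf affine} if it normalizes $\mathfrak n$, and {\bf unipotent affine} if moreover it acts unipotently on $\mathfrak n$. Minimal sets and $\omega$-limit sets refer to the euclidean topology.

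\begin{mainthm}\label{A}
Let $f$ be an automorphism of a complex projective manifold $X$ with zero topological entropy.
\begin{enumerate}
\item Every minimal set $\cM$ of $f$ is a compact real analytic submanifold of $X$. Its components are nilmanifolds of step at most $2$, and an iterate of $f$ acts on each of them as a minimal unipotent affine map. The set $\cM$ carries a unique invariant probability measure $m_\cM$.
\item For every $x\in X$, the set $\omega(x)$ is minimal, and it contains a point $x_+$ such that
$\mathrm{dist}(f^n(x),f^n(x_+))=O(1/n)$ as $n\to+\infty$.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{B}
The ergodic invariant probability measures of $f$ are the measures $m_\cM$. For every $x\in X$ and every continuous function $\varphi$ on $X$,
\[
\frac1n\sum_{j\leq n}\varphi(f^j(x))\longrightarrow\int\varphi\,dm_{\omega(x)}
\quad\text{and}\quad
\frac1n\sum_{j\leq n}\boldsymbol{\mu}(j)\,\varphi(f^j(x))\longrightarrow 0,
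\]
where $\boldsymbol{\mu}$ is the M\"obius function. The averages of $\varphi(f^p(x))$ over the primes $p\leq n$ converge too.
\end{maincor}

The rate $1/n$ is attained by $z\mapsto z+1$ on $\bbP^1$. Minimal sets of step exactly $2$ occur in dimension $3$ (Example~\ref{eg:heis}). Both statements fail for real analytic diffeomorphisms: Furstenberg \cite{Fu} constructed one on the $2$-torus which has zero entropy and is minimal, but is not uniquely ergodic.

\subsection{Zariski dense orbits}
An automorphism is {\bf wild} if all its orbits are Zariski dense \cite{RRZ}. We deduce Theorem~\ref{A} from the following classification, applied to the Zariski closure of an orbit.

\begin{mainthm}\label{C}
Let $f$ be an automorphism of a complex projective manifold $X$ with zero entropy and a Zariski dense orbit. Then the Albanese map $a\colon X\to A$ is a submersion with connected fibers, $f$ induces a wild automorphism of $A$, and an iterate of $f$ preserves an $a$-ample line bundle.
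\end{mainthm}

So $f$ is a projective linear cocycle over a unipotent affine map of an abelian variety. We describe all such cocycles in Section~\ref{sec:bundles}. When $b_1(X)=0$, the theorem says that an iterate of $f$ is the restriction of a linear automorphism of some $\bbP^n\supset X$.

\subsection{Earlier work}
For surfaces, the structure of zero entropy automorphisms goes back to Gizatullin \cite{Gi}; see \cite[\S\S5--6]{CPR}. For parabolic automorphisms of hyperk\"ahler manifolds, orbit closures in the smooth fibers of an invariant Lagrangian fibration are studied in \cite{AV,ACa}. For arbitrary $X$, the known results concern the growth of degrees and volumes; see \cite{CPR,LOZ,HJ} and their references. The conjecture that minimal, or wild, automorphisms exist only on tori \cite{CPR,RRZ} is studied for threefolds in \cite{OZ}. Its projective, zero entropy case is a by-product of Theorem~\ref{C} (Remark~\ref{rem:wild}).

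\subsection{Method}
Assuming that Theorem~\ref{C} fails, we construct polarizations $Q_t$ that $f$ distorts by a bounded amount. We then compare jets of sections, on a torus bundle over the square of a variety, at a general point and along the diagonal. This comparison comes from OpenAI's proof of nonvanishing \cite{Op}; its form with determinants of ordinary jets is due to Hu, Ji and Liu and to Cao and P\u{a}un (see \cite{HJL}). We use it twice. In Section~\ref{sec:thin} the torus bundle is built from the action of $f$ on $\Pic(X)$. In Section~\ref{sec:end} the bundle is trivial, and the diagonal is replaced by the graphs of many iterates of $f$. The analysis of base loci follows ideas of \cite{EKL,Na,HK,Ph}.

The only recent result that we use without proof is the existence of minimal models \cite{Op,HJL}, in the form of Theorem~\ref{thm:mmp}. The projectivity of $X$ is used throughout.

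\begin{que}
Does Theorem~\ref{A} hold for all compact K\"ahler manifolds?
\end{que}

\Part{Part I.-- From Zariski dense orbits to nilmanifolds}

\section{Preliminaries}

\subsection{Systems and fibrations}
A {\bf system} is a connected projective manifold $X$ with an automorphism $f$ of zero entropy. This means that the classes $H_n=(f^n)^*H$ grow polynomially for one, hence every, nef and big class $H$. Products, factors, equivariant generically finite covers, and equivariant resolutions of invariant subvarieties of systems are therefore systems.

We freely replace $f$ by an iterate, and {\bf invariant} means invariant under some iterate. If $(f^m)^*$ is unipotent on cohomology, set $N=\frac1m\log (f^m)^*$. This operator commutes with equivariant pull-backs, and kills $K_X$ and the classes of periodic divisors. We may assume $H_n=e^{nN}H$.

An {\bf invariant fibration} is a dominant rational map $\pi\colon X\dasharrow Y$ whose general fibers are irreducible, of positive dimension, and permuted by $f$; the base may be a point. Its {\bf fiber} is a very general fiber. As $f$ acts biregularly on Chow varieties, equivariant resolution turns $\pi$ into a morphism of systems. The finitely many prime divisors lying over its critical values are then periodic, and any other vertical prime divisor differs from a pull-back by a combination of these. Hence
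\begin{equation}\label{eq:vert}
N[D]\in\pi^*\big(N\,\NS(Y)_\Q\big)\quad\text{if each component of $D$ is vertical or periodic.}
\end{equation}
We write $\alpha\preceq\beta$ if $\beta-\alpha$ is pseudo-effective, and we usually omit pull-backs from the notation.

\subsection{Exponents and weights}
Let $F$ be the fiber of an invariant fibration and $H$ a nef and big class. Let $s=s(F)$ be the largest integer such that $N^sH\not\equiv0$ on $F$.

\begin{lem}\label{lem:even}
The integer $s$ is even, $N^sH$ is nef on $F$, and $N^{s+1}\alpha\equiv0$ on $F$ for every class $\alpha$. If $N\beta\equiv 0$ on $F$ for some class $\beta$ which is big on $F$, then $s=0$.
\end{lem}

\begin{proof}
The polynomial $n\mapsto H_n|_F$ is nef for all $n\in\Z$; this gives the first two claims. For the others, apply $(f^n)^*$ to inequalities $\pm\alpha\preceq CH$ and $H\preceq C\beta$.
\end{proof}

In particular, $s(F)$ depends neither on $H$ nor on the equivariant model. The next lemma is in the spirit of the $\mathfrak{sl}_2$ arguments of Hu and Jiang.

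\begin{lem}\label{lem:weights}
Let $M$ be a divisor class on a birational model of $X$, with $f^*M\equiv M$ on $F$ after pull-back to a common model. Let $j+n=\dim F$. The multilinear form $M^j\cdot\alpha_1\cdots\alpha_n\cdot F$ on $\NS(X)_\R$ is annihilated by the derivation $N$. It vanishes if $\alpha_l\in\mathrm{Im}(N^{r_l})$ and $\sum_l(s-2r_l)<0$.
\end{lem}

\begin{proof}
The form is $f$-invariant because $f$ maps fibers to fibers. Let $\mathcal V$ be the image of $\NS(X)_\R$ in $\NS(F)_\R$, and complete $N$ to an $\mathfrak{sl}_2$-triple acting on $\mathcal V$. The weights are at most $s$, and $N$ lowers them by $2$. So $\alpha_1\otimes\dots\otimes\alpha_n$ is a sum of tensors of negative weight. These lie in $N(\mathcal V^{\otimes n})$.
\end{proof}

\subsection{The Albanese map}
Having a Zariski dense orbit is preserved by iterates, factors and generically finite covers.

\begin{lem}\label{lem:alb}
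Let $(X,f)$ be a system with a Zariski dense orbit.
\begin{enumerate}
\item The Albanese map $a\colon X\to A$ is a surjective submersion with connected fibers, and $f$ is wild on $A$.
\item If the fiber $W$ of an invariant fibration is contracted by $a$, then $b_1(W)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Ueno's theorem, the quotient of $a(X)$ by its stabilizer is of general type. It has a Zariski dense orbit, so it is a point, and $a$ is onto. We may assume that $f$ acts on $A$ by $v\mapsto Uv+b$ with $U$ unipotent. The point $b$ generates a Zariski dense subgroup of $A/(U-\Id)A$, so this map is wild \cite[Theorem~7.2]{RRZ}. The critical values of $a$ form a proper, closed, invariant set, which must be empty. The finite part of the Stein factorization of $a$ is then an isogeny, hence an isomorphism.

(2) Let $X\to Y$ be the fibration. Along a dense orbit, the fibers are isomorphic, and an abelian variety has finitely many polarizations of a given degree up to automorphisms \cite{NN}. So the polarized Picard varieties of the smooth fibers have constant moduli, and the monodromy group $\Gamma$ of $H^1(W)$ is finite. Let $X'\to Y'$ be an equivariant resolution of the base change that kills this monodromy. An iterate of $f$ lifts to $X'$ and commutes with $\Gamma$. By (1), it is wild on $A'=\Alb(X')$.

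Let $\gamma\in\Gamma$ act on $A'$ with linear part $g$. On $A'/\ker(g-\Id)^0$, the fixed points of $\gamma$ form a finite, non-empty, $f$-invariant set. So this quotient is a point, and $g=\Id$. Thus $H^1(X;\C)=H^1(X';\C)$. By Deligne's invariant cycle theorem, this space surjects onto $H^1(W;\C)$. The restriction map is zero when $a(W)$ is a point.
\end{proof}

Let $\Phi$ be the fiber of $a$. {\sl To prove Theorem~\ref{C} it suffices to show that $s(\Phi)=0$.} Indeed, since $b_1(\Phi)=0$, a high multiple $H$ of an ample line bundle then satisfies $f^*H\simeq H\otimes a^*J$ for some $J\in\Pic(A)$. If $r$ is the rank of $a_*H$, the line bundle $H^{r}\otimes a^*\det(a_*H)^{-1}$ is invariant.

\section{Vector bundles over wild automorphisms}\label{sec:bundles}

In this section $A=\mathfrak a/\Lambda$ is an abelian variety, and $f(v)=Uv+b$ is wild, with $U$ unipotent. Every non-empty invariant constructible subset of $A$ is equal to $A$. The map $f$ lifts to a wild map through each multiplication $[n]\colon A\to A$. Set $A_1=\ker(U-\Id)^0$.

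Recall from \cite{Ma,Mu} that a homogeneous (that is, translation invariant) vector bundle is an iterated extension of elements of $\Pic^0$. A bundle is {\bf unipotent} if it is an iterated extension of trivial line bundles. It is then flat, with monodromy $\lambda\mapsto e^{\nu(\lambda)}$, where $\nu$ is an $\R$-linear map on $\mathfrak a$ whose values are commuting nilpotent matrices.

\begin{pro}\label{pro:bundles}
Let $\cE$ be a vector bundle on $A$ with an isomorphism $f^*\cE\simeq\cE$.
\begin{enumerate}
\item The restriction of $\cE$ to each translate of $A_1$ is homogeneous.
\item After pull-back by some $[n]$, $\cE$ has an invariant complete flag and an invariant splitting $\bigoplus_iL_i\otimes\mathcal U_i$, where the $L_i$ are line bundles with $f^*L_i\simeq L_i$ and the $\mathcal U_i$ are unipotent.
\end{enumerate}
\end{pro}

\begin{proof}
(1) Let $\cE_x$ be the pull-back of $\cE$ by the map $A_1\to A$, $u\mapsto x+u$. Since $f(x+u)=f(x)+u$, the constructible set $\{x:\cE_x\simeq\cE_0\}$ is invariant. So it is equal to $A$. Taking $x\in A_1$ shows that $\cE_0$ is homogeneous.

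(2) We first show, by induction on $\dim A$, that a bundle with $f^*\cE\simeq\cE\otimes J$, $J\in\Pic(A)$, has an invariant line subbundle after pull-back by some $[n]$. If $A$ is a point, take an eigenvector. In general, after a pull-back and a twist, $\det\cE$ is trivial. Then $J$ is torsion, and one more pull-back makes it trivial. By (1), there is $\xi\in\Pic^0(A)$ such that all $\cE_x\otimes\xi^{-1}$ have a non-zero section. Let $p\colon A\to A/A_1$ be the projection and $\cE'=p_*(\cE\otimes\xi^{-1})$. As $f^*\xi\otimes\xi^{-1}$ comes from $A/A_1$, the bundle $\cE'$ is invariant up to a twist. By induction we may assume that it has an invariant line subbundle $L'$. The equivariant map $p^*L'\otimes\xi\to\cE$ is not zero, so it vanishes nowhere. Repeating this, we get the flag.

Next, let $L$ be a non-trivial line bundle with $f^*L\simeq L$. We claim that $H^*(A,L)=0$. By (1), $L$ restricts to the same element of $\Pic^0(A_1)$ on all fibers of $p$. If this element is not trivial, all $R^ip_*L$ vanish. Otherwise $L$ descends to $A/A_1$, and we conclude by induction and the Leray spectral sequence. Hence there are no homomorphisms and no extensions between non-isomorphic quotients of the flag. So $\cE$ is canonically the direct sum of its isotypic parts.
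\end{proof}

\begin{pro}\label{pro:linear}
Let $\cE=\bigoplus L_i\otimes\mathcal U_i$ be as above, and let $x$ be a point of the bundle of lines $\bbP(\cE)$. There is an $f$-invariant real analytic submanifold $\Xi\subset\bbP(\cE)$ which is a nilmanifold of step at most $2$, on which $f$ is unipotent affine, and which contains a point $x_+$ with $\mathrm{dist}(f^n(x),f^n(x_+))=O(1/n)$.
\end{pro}

\begin{proof}
Give $L_i$ a hermitian metric with translation invariant curvature. It is unique up to a constant, so $f$ lifts to an isometry of $L_i$. This determines a lift to $\mathcal U_i$. On the universal cover, the latter is given by a holomorphic matrix with
\[
B(v+\lambda)=e^{\nu(U\lambda)}B(v)e^{-\nu(\lambda)}\qquad(\lambda\in\Lambda).
\]
So $B$ has polynomial growth, hence is a polynomial, and the identity extends to all $\lambda\in\mathfrak a$. The map $(v,w)\mapsto e^{-\nu(v)}w$ is a real analytic trivialization $\mathcal U_i\simeq A\times\C^{r_i}$. In it, $f$ acts by the {\sl constant} matrix $B_i=e^{-\nu(b)}B(0)$.

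Write $x=[\sum u_i\otimes w_i]$, with unit vectors $u_i\in L_i$ and $w_i\in\C^{r_i}$. By the Jordan decomposition, there are $\varrho>0$ and $e\geq0$ such that
\[
\varrho^{-n}n^{-e}\,(B_i^nw_i)_i=\sum_\alpha\zeta_\alpha^n\,w_\alpha+O(1/n).
\]
Here the sum is not empty, $|\zeta_\alpha|=1$, the $w_\alpha$ are linearly independent, and $w_\alpha$ is an eigenvector of one $B_{i(\alpha)}$ with eigenvalue $\varrho\zeta_\alpha$. Set $x_+=[\sum_\alpha u_{i(\alpha)}\otimes w_\alpha]$. Let $\Xi$ be the set of points $[\sum_\alpha u_\alpha\otimes w_\alpha]$, where the $u_\alpha\in L_{i(\alpha)}$ are unit vectors over a common point of $A$. The distance estimate and the invariance of $\Xi$ are clear.

Fix an index $\alpha_0$. Then $\Xi$ is the fiber product of the circle bundles of the $L_{i(\alpha)}\otimes L_{i(\alpha_0)}^{-1}$, $\alpha\neq\alpha_0$, and $f$ preserves their Chern connections. The curvatures are constant. So the horizontal lifts of constant vector fields and the generators of the circle actions span a nilpotent Lie algebra of class at most $2$, which trivializes $T\Xi$. The map $f$ acts on it by $U\oplus\Id$.
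\end{proof}

\begin{eg}\label{eg:heis}
Let $C$ be an elliptic curve and $b\in C$ a point generating a dense subgroup. The map $f(x,y)=(x+b,y+x)$ is minimal on $A=C^2$ \cite{Fu}. Let $L_0\in\Pic(C)$ have degree $1$, and set $\xi=L_0\otimes t_b^*L_0^{-1}$ and $L=L_0\boxtimes\xi$. Then $f^*L\simeq L$. An isometric lift of $f$ gives a zero entropy automorphism of the threefold $\bbP(\cO\oplus L)$, which preserves the circle bundle $\Xi$ of $L$. A minimal subset of $\Xi$ meets each fiber in one orbit of its stabilizer in the circle group. A finite stabilizer would make a power of $L$ topologically trivial. So $\Xi$ is minimal. It is the product of a Heisenberg nilmanifold and a $2$-torus.
\end{eg}

\section{Proof of Theorem~\ref{A} and Corollary~\ref{B}}

We assume Theorem~\ref{C}. A unipotent affine map is a translation on a homogeneous space of the nilpotent group $\mathcal N\rtimes\Z$. So each of its orbit closures is a finite union of subnilmanifolds, and is minimal and uniquely ergodic \cite{Le}. We also use Parry's theorem \cite{Pa}: a homeomorphism that commutes with a minimal unipotent affine map is affine.

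Let $x\in X$. After passing to an iterate, the Zariski closure $Z$ of its orbit is irreducible, and $x$ is a smooth point of $Z$. Let $Z_1\to Z$ be an equivariant resolution. By Theorem~\ref{C}, $Z_1$ embeds equivariantly in the projectivization of an invariant bundle on $\Alb(Z_1)$. Base change by some $[n]$ gives an \'etale Galois cover $Z_2\to Z_1$, with $Z_2\subset\bbP(\cE)$ and $\cE$ as in Proposition~\ref{pro:linear}.

Apply that proposition to a lift of $x$. The orbit closure of $x_+$ is minimal, so it is the $\omega$-limit set of the lift, and it lies in $Z_2$. Projecting to $X$, we get Assertion (2) for an iterate of $f$. It follows for $f$, because $f$ is Lipschitz and a minimal point of an iterate is a minimal point of $f$.

Now let $x$ lie in a minimal set $\cM$. For each iterate of $f$, $\cM$ is a finite disjoint union of minimal sets. The one containing $x$ avoids the singular locus of $Z$. So it is the image of a minimal set $\cM_2\subset Z_2$, which by the above is an orbit closure in some $\Xi$. For a further iterate, we may assume that $\cM_2$ is a connected nilmanifold and that $f$ commutes with the Galois group. The Galois translates of $\cM_2$ are then equal or disjoint. Its image is therefore the submanifold $\cM_2/\Gamma$, where $\Gamma$ is the stabilizer of $\cM_2$.

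Each $\gamma\in\Gamma$ is affine by Parry's theorem. On the maximal torus quotient of $\cM_2$ its linear part is trivial, by the fixed point argument of Lemma~\ref{lem:alb}. So its action on $\mathfrak n$ is unipotent and of finite order, hence trivial. Thus $\cM_2/\Gamma$ is a nilmanifold for the same group $\mathcal N$. This proves (1).

Equidistribution follows from (2) and unique ergodicity, and Birkhoff's theorem then gives the list of ergodic measures. For the other claims of Corollary~\ref{B}, we may take $\varphi$ Lipschitz. Then $\varphi(f^j(x))$ is a nilsequence up to an error $O(1/j)$. Nilsequences are orthogonal to $\boldsymbol\mu$ and have convergent averages along the primes \cite[Theorems~1.1 and~7.1]{GT}. \qed

\begin{rem}\label{rem:wild}
If a system $(X,f)$ is wild, then $X$ is an abelian variety. Indeed, $Z_2$ is wild. Take the smallest member of the invariant flag of $\bbP(\cE)$ that contains $Z_2$. Then $Z_2$ is disjoint from the next member, so it is finite over the base, and $X=A$.
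\end{rem}

\Part{Part II.-- Proof of Theorem~\ref{C}}

\section{Base loci}\label{sec:loci}

Let $Z$ be the fiber of a family $\mathcal Z$ of projective manifolds, and $D=\dim Z$. Let $\Theta$ be a $\Q$-line bundle on $\mathcal Z$ which is nef and big on $Z$, and write $\deg V=\Theta^{\dim V}\cdot V$. All data are defined over a countable algebraically closed field $k_0$. A point is {\bf generic} if it lies on no proper $k_0$-subvariety of $\mathcal Z$. Generic points are conjugate under $\mathrm{Aut}(\C/k_0)$.

For a finite set $\Sigma\subset Z$, let $B_\beta(\Sigma)$ be the common zero set of the sections of $k\Theta|_Z$, $k\geq1$, that vanish to order at least $k\beta$ on $\Sigma$. Set $\tau(\Theta;\Sigma)=\sup\{\beta:B_\beta(\Sigma)\neq Z\}$. Let $\tau=\tau(\Theta)$ be this number for a single generic point, and let $\varepsilon=\varepsilon(\Theta)$ be the Seshadri constant there. Then
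\begin{equation}\label{eq:minima}
\varepsilon^D\leq\Theta^D\leq\tau^D,\qquad \deg V\geq\varepsilon^{\dim V},\qquad \Theta^D\leq D!\,\varepsilon\,\tau^{D-1}
\end{equation}
for every subvariety $V$ through a generic point. The last inequality follows from the theorem of Ambro and Ito on successive minima \cite{AI}; the others are standard.

We use two more facts. First, let $V_1,\dots,V_n$ be components of codimension $c$ of $B_\beta(\Sigma)$. If all the defining sections vanish to order at least $k\gamma$ along them, then
\begin{equation}\label{eq:bezout}
\gamma^c\sum\deg V_i\leq\Theta^D.
\end{equation}
To see this, cut successively by $c$ general sections, discarding the components of codimension less than $c$ that lie in the base locus. Second, let $g$ be a birational map such that $\kappa\Theta-g^*\Theta$ is big, let $\Sigma$ consist of generic points, and let $V$ contain a generic point. Then
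\begin{equation}\label{eq:transport}
V\subset B_\beta(\Sigma)\ \Longrightarrow\ gV\subset B_{\kappa\beta}(g\Sigma).
\end{equation}
For this, multiply pulled back sections by a section of a multiple of $\kappa\Theta-g^*\Theta$ that does not vanish at that point.

\begin{lem}[cf.\ \cite{EKL}]\label{lem:diff}
Let $\cG$ be a finite set of birational maps of $Z$, $z$ a generic point, and $V\subset B_\beta(\cG z)$ a subvariety through a generic point. A section of $k\Theta$ that vanishes to order $k(\beta+\gamma)$ on $\cG z$ vanishes to order at least $k\gamma$ along $V$.
\end{lem}

\begin{proof}
Let $v$ be a very general point of $V$. Let $I\subset Z\times Z$ be the locus of $(z,v)$ over the algebraic closure of the field of definition of $Z$. Both projections of $I$ are submersive at $(z,v)$, and $v'\in B_\beta(\cG z')$ for generic $(z',v')\in I$. Extend the section to a holomorphic family $\phi(z',\cdot)$, for $z'$ near $z$, with the same vanishing on $\cG z'$. Its $z'$-derivatives of order at most $k\gamma$ vanish to order $k\beta$ on $\cG z'$. So they vanish on $I$. If $v'\mapsto(\zeta(v'),v')$ is a local section of $I$ through $(z,v)$, we get $\phi(z,v')=O(|z-\zeta(v')|^{k\gamma})=O(|v'-v|^{k\gamma})$.
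\end{proof}

\begin{lem}\label{lem:fibration}
Let $g$ be a birational map of $\mathcal Z$ that permutes the fibers, with $g^*\Theta\preceq C\Theta$ on $Z$. There is a constant $C_1=C_1(C,D)$ with the following property. If $\tau>C_1\varepsilon$, there is a $g$-invariant fibration of $\mathcal Z$ whose fiber $V\subset Z$ satisfies
\[
0<\dim V<D,\qquad \tau^{\codim V}\deg V\leq C_1\Theta^D.
\]
It is also invariant under any given torus that acts on the fibers and preserves $\Theta$.
\end{lem}

\begin{proof}
Set $\kappa=C+2$. For generic $z$ and $\varepsilon<\beta<\tau$, the number $\dim_zB_\beta(z)$ lies in $[1,D-1]$ and is non-decreasing in $\beta$. If $\tau/\varepsilon$ is large, it takes the same value at $\beta$, $\kappa\beta$ and $\kappa^2\beta$ for some $\beta\geq\kappa^{-2D-1}\tau$. Let $V$ be a component of $B_\beta(z)$ through $z$ of that dimension. It is a component of all three loci. Lemma~\ref{lem:diff} and \eqref{eq:bezout} give the bound on $\deg V$.

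Let $v$ be very general in $V$; it is a generic point. By Lemma~\ref{lem:diff}, $B_{\kappa\beta}(v)\subset B_{\kappa^2\beta}(z)$, and the latter set equals $V$ near $v$. By dimension, $B_\beta(v)$ and $B_{\kappa\beta}(v)$ both equal $V$ near $v$. So, at any generic point $z$, these two loci have one and the same component $V_z$ through $z$, and $V_v=V_z$ for very general $v\in V_z$. Thus $z\mapsto[V_z]$ is a rational map to a Chow variety, with fibers $V_z$. It is invariant by \eqref{eq:transport}.
\end{proof}

\begin{lem}[cf.\ \cite{Ph}]\label{lem:zero}
Let $\Z^n$ act birationally on $Z=\mathcal Z$, with $g^*\Theta\preceq C\Theta$ for all $g\in\cG=[-t,t]^n$. Let $z$ be generic. There is a subvariety $V\neq Z$ through $z$ such that
\[
\tau(\Theta;\cG z)^{\codim V}\sum\deg V'\leq C_1(C,D)\,\Theta^D,
\]
where $V'$ runs over the distinct translates $gV$ with $|g|\leq t/(3D)$.
\end{lem}

\begin{proof}
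For $0\leq r\leq3D$, set $\cG_r=\{|g|\leq rt/(3D)\}$, $\beta_r=\kappa^{r-3D-1}\tau(\Theta;\cG z)$, and $B_r=B_{\beta_r}(\cG_rz)$, with $\kappa=C+2$. These proper subsets increase with $r$, so four consecutive ones $B_r,\dots,B_{r+3}$ have the same dimension at $z$. Let $V$ be a component of $B_r$ through $z$ of that dimension, and let $g\in\cG_1$. By \eqref{eq:transport}, $gV\subset B_{r+1}$, and $g^{-1}$ maps any component of $B_{r+2}$ containing $gV$ into $B_{r+3}$. So $gV$ is a component of $B_{r+2}$. Apply Lemma~\ref{lem:diff} and \eqref{eq:bezout} with $\gamma=\beta_{r+2}-\beta_{r+1}$.
\end{proof}

\section{A family of polarizations}\label{sec:setup}

From now on, $(X,f)$ is a counterexample to Theorem~\ref{C} of minimal dimension $d$. So $s=s(\Phi)\geq2$. As before, $U$ is the linear part of $f$ on $A$ and $A_1=\ker(U-\Id)^0$.

\subsection{The largest factor}
Among the invariant fibrations through which $a$ factors, choose $\pi\colon X\to Y$ with $\dim Y$ maximal, and make it a morphism. Let $W_0$ be its fiber. The Albanese variety of $Y$ is $A$. Since $\dim Y<d$, there is an invariant line bundle $R$ on $Y$ which is ample over $A$. Fix an ample line bundle $H$ on $X$ such that
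\[
L=N^sH
\]
is the class of a line bundle. As $a$ is smooth, the proof of Lemma~\ref{lem:even} shows that $L$ is nef on all its fibers.

\begin{lem}\label{lem:W0}
The fiber of every invariant fibration contains $W_0$, and $L\not\equiv0$ on $W_0$.
\end{lem}

\begin{proof}
Let $X\dasharrow Y'$ be an invariant fibration. Theorem~\ref{C} holds for $Y$ and $Y'$, so $N$ kills their ample classes on $\Phi$. Since $s>0$, the map $X\dasharrow Y\times Y'$ is not generically finite (Lemma~\ref{lem:even}). By maximality, its Stein factorization is $\pi$.

If $L\equiv0$ on $W_0$, then $N^{s-1}H\equiv0$ on $W_0$, because $s(W_0)$ is even. As $b_1(W_0)=0$, this class is represented by a vertical $\Q$-divisor. By \eqref{eq:vert} and Theorem~\ref{C} for $Y$, we get $L\equiv0$ on $\Phi$, a contradiction.
\end{proof}

\subsection{A minimal model}\label{par:mmp}
The next statement combines the existence of minimal models (\cite{Op}, \cite[Theorem~1.1]{HJL}) with \cite[Theorems~A and~B]{TX}.

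\begin{thm}\label{thm:mmp}
Let $X\to A$ be a morphism of projective manifolds and $P$ a line bundle on $X$ which is nef over $A$. Some $(K_X+P)$-minimal model program over $A$ terminates, with a minimal model or with a Mori fiber space.
\end{thm}

Apply it with $P=(2d+2)(L+R)$. A $(K+P)$-negative extremal ray is $K$-negative, so it is spanned by a rational curve of anticanonical degree at most $2d$. Hence $L$ and $R$ vanish on it. So at each step $L$ and $R$ descend as line bundles, and the program runs over $Y$.

It does not end with a Mori fiber space. Otherwise $W_0$ would be covered by curves of $L$-degree $0$. On $W_0$, $\varepsilon(H+tL)$ would stay bounded as $t\to\infty$, while $\tau(H+tL)\to\infty$. Lemma~\ref{lem:fibration} would then contradict Lemma~\ref{lem:W0}.

So we obtain a minimal model $X_{\min}\to Y$. On a common resolution $\hat X$ of $X$ and $X_{\min}$,
\[
K_X+P=M+E,
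\]
where $M$ comes from $X_{\min}$ and is nef over $A$, and $E\geq0$ is exceptional over $X_{\min}$. By the negativity lemma, $E$ is determined by the numerical class of $K_X+P$ over $A$, which is invariant. Therefore
\begin{equation}\label{eq:Minv}
f^*M-M\equiv(2d+2)(f^*L-L).
\end{equation}
Intersections with $M$ are computed on $\hat X$.

For an invariant abelian subvariety $G\subset A$, let $F_G$ be the fiber of $X\to A/G$. We call $G$ {\bf admissible} if $G\subset A_1$ and $s(F_G)=s$; for instance, $G=0$ is admissible. Assume $G$ is admissible. On $F_G$, the classes $L$ and $M$ are then invariant, and $L$ is nef. The class $R$ is nef there too, by Proposition~\ref{pro:bundles}(1) applied to the direct images of its powers. Since rational curves lie in the fibers of $a$, the cone theorem and the above bound on degrees show that $M-L-R$ is nef on $F_G$. So
\[
Q_t=H+tM+t^2L
\]
is nef and big on $F_G$.

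Below, $t$ tends to infinity along integers for which all fractional powers of $t$ that appear are integers. The symbol $\lesssim$ denotes $\leq$ or $\preceq$ up to a constant factor, independent of $t$ and of the auxiliary integers $j,k$. On $F_G$ we have $f^*Q_t\lesssim Q_t$. Expanding the nef classes $t^{2-s}H_{\pm t}$, we also find a constant $C$ such that
\begin{equation}\label{eq:small}
C(H+t^2L)\pm tN^{s-1}H\ \text{ is nef on }F_G.
\end{equation}

\subsection{Thin fibrations}
For a subvariety $V\subset F_G$, the number $Q_t^{\dim V}\cdot V$ is a polynomial in $t$. Its coefficients are non-negative, with denominators bounded independently of $V$. Let $v(V)$ be its degree. Then $Q_t^{\dim V}\cdot V\gtrsim t^{v(V)}$, uniformly in $V$. An invariant fibration is {\bf thin} if its fiber $F$ lies in $F_G$ for an admissible $G$, and $v(F)<\dim F$. This inequality means that $M^jL^iH^k\cdot F=0$ whenever $i\geq k$.

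\begin{pro}\label{pro:numerics}
Either there is a thin fibration, or $s=2$, $A$ is admissible and $v(X)=d$.
\end{pro}

\begin{proof}
By Lemma~\ref{lem:weights}, $M^jL^iH^k\cdot F_G=0$ if $G$ is admissible and $i>k$.

\step{Case 1.-- $s\geq4$.} We show that $\Phi$ is thin. The invariant class $M$ is not big on $\Phi$, since $s>0$. So suppose that $M^jL^iH^i\cdot\Phi>0$ with $i\geq1$. Set $L'=N^{s-1}H$ and
\[
\langle\alpha,\beta\rangle=\alpha\cdot\beta\cdot M^jL^{i-1}H^{i-1}\cdot\Phi.
\]
This form has at most one positive eigenvalue, by the Hodge index theorem. By Lemma~\ref{lem:weights}, $L$ and $L'$ are isotropic, and $L'$ and $NH$ are orthogonal to $L$. As $\langle L,H\rangle>0$, the form is negative semi-definite on $L^\perp$. Hence $\langle L',NH\rangle=0$. Applying the derivation $N$ to $L'L^{i-1}H^i$ gives $\langle L,H\rangle+i\langle L',NH\rangle=0$, a contradiction.

\smallskip
Now let $s=2$. Since $a$ is smooth and $b_1(\Phi)=0$, we have $N^3H=a^*h$ for a class $h\in\NS(A)_\Q$, which we view as a hermitian form. As $Nh$ vanishes on $A_1$, we get $s(F_{A_1})\leq3$, hence $s(F_{A_1})=2$. So all $G\subset A_1$ are admissible, and $h$ vanishes on $A_1$. If $A_1=A$, then $v(X)\leq d$ and we are done. Otherwise set $A_2=(\ker(U-\Id)^2)^0\neq A_1$. Then $N^2h=0$ on $A_2$, so $s(F_{A_2})\in\{2,4\}$.

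\step{Case 2.-- $s(F_{A_2})=2$.} Let $\omega$ be an ample class on $A$. On $A_2$, $N^2\omega$ is the pull-back of an ample class on $A_2/A_1$. So $F_{A_1}$ is proportional to $(N^2\omega)^g\cdot F_{A_2}$, where $g=\dim A_2/A_1>0$. By \eqref{eq:Minv}, Lemma~\ref{lem:weights} applies on $F_{A_2}$. It gives $M^jL^iH^k\cdot F_{A_1}=0$ for $i+g>k$. Thus $F_{A_1}$ is thin.

\step{Case 3.-- $s(F_{A_2})=4$.} On $A_2$, the class $Nh$ is non-zero and comes from $A_2/A_1$. Let $B\subset A_2/A_1$ be a smooth generating curve. Let $(x_l)$ be a basis of holomorphic $1$-forms on $A_2/A_1$, orthonormal on $B$. On $A_2$ we can write
\[
h=\sqrt{-1}\sum_l(y_l\wedge\bar x_l+x_l\wedge\bar y_l),
\]
with holomorphic $1$-forms $y_l$ that do not all vanish on $A_1$. Set $\alpha=\sqrt{-1}\sum y_l\wedge\bar y_l$. Its kernel on $A_1$ is the intersection of $A_1$ with the kernel of the rational form $h|_{A_2}$. So $\alpha|_{A_1}$ is the pull-back of a K\"ahler form on a quotient $A_1/G$ of dimension $g>0$.

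Let $\Gamma$ be a curve in the very general fiber $F_{A_1}$. It deforms with the fiber. So it is numerically equivalent to the fibers of a surface $S$ fibered over a cover of $B$, of some degree $e$, and mapping to a fiber of $X\to A/A_2$. By Fubini's theorem,
\[
(Nh)^2\cdot S=h\cdot Nh\cdot S=0,\quad h^2\cdot S=-2e\,(\alpha\cdot\Gamma),\quad L\cdot Nh\cdot S=e\,(Nh\cdot B)(L\cdot\Gamma).
\]
The polynomial $H_n^2\cdot S$ is non-negative on $\Z$ and has degree at most $6$. Its coefficient of $n^6$ is $(h^2/36+L\cdot Nh/24)\cdot S$. Hence $\alpha\cdot\Gamma\leq C\,L\cdot\Gamma$, with $C$ independent of $\Gamma$. So $L-\omega$ is nef on $F_{A_1}$ for some ample $\Q$-class $\omega$ on $A_1/G$. Therefore
\[
M^jL^iH^k\cdot F_G\lesssim M^jL^{i+g}H^k\cdot F_{A_1},
\]
which vanishes for $i+g>k$. Thus $F_G$ is thin.
\end{proof}

The next section provides the tools to exclude both alternatives.

\section{Determinants of jets}\label{sec:jets}

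\subsection{Twisted tensors}
Let $W\subset F_G$, with $G$ admissible, be the fiber of an invariant fibration which is a composition of morphisms $X\to Y\to Y'$. Let $\hat W$ and $W_{\min}$ be its models in $\hat X$ and $X_{\min}$. Set
\[
w=\dim W,\qquad\theta=v(W)/w,\qquad \Qb=t^{-\theta}Q_t,\qquad Q^\sharp=t^{-\theta}\big(H+t(K_X+P)+t^2L\big).
\]
Then $\Qb^w\cdot W\asymp1$. Since $Q^\sharp-\Qb$ is effective, sections of $k\Qb$ on $\hat W$ can be viewed as sections of $kQ^\sharp$ on $W$.

\begin{lem}\label{lem:tensors}
Let $\cL$ be a line bundle on $X$ with $\cL\preceq kQ^\sharp$ on $W$, and let $j\leq kt^{1-\theta}$.
\begin{enumerate}
\item If $k$ is large in terms of $t$, then $h^0(W,\Sym^j\Omega_W\otimes\cL)\lesssim(j+1)^{w-1}k^w$.
\item If a non-zero section of $\Omega_W^{\otimes j}\otimes\cL$ vanishes to order $\mu$ on a finite set $\Sigma$ of generic points, then $\mu\lesssim j+k\,\tau(\Qb;\Sigma)$.
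\end{enumerate}
\end{lem}

\begin{proof}
On $W$, $P$ is nef and $K_W+P$ is pseudo-effective. Campana and P\u{a}un \cite{CP} prove that the orbifold cotangent bundle of a log smooth pair with pseudo-effective log canonical class has non-negative minimal slope for every movable curve class $\Gamma$. Apply this to a general boundary in the class $P+(\text{small ample})$. As maximal slopes add under tensor products, we get
\begin{equation}\label{eq:CP}
\mu_{\max,\Gamma}(\Omega_W^{\otimes j})\leq j\,(K_W+P)\cdot\Gamma.
\end{equation}
The same holds on blow-ups of $W$. Fix a sufficiently ample class $H'$ on $X_{\min}$, and set $Q'=t^{-\theta}(H'+tM+t^2L)$. This class is ample on $W_{\min}$, and $Q'\lesssim\Qb$. The push-forwards of $\cL$ and of $j(K_W+P)$ to $W_{\min}$ are both $\preceq kQ'$.

(1) Let $\Gamma$ be a curve cut out on $W_{\min}$ by general members of $|b_1Q'|,\dots,|b_{w-1}Q'|$. It lies in the open set where $W_{\min}$ and $W$ are isomorphic. For suitable large $b_l$, the theorem of Mehta and Ramanathan and \eqref{eq:CP} show that $(\Sym^j\Omega_W\otimes\cL)|_\Gamma$ has maximal slope at most $2kQ'\cdot\Gamma$. Filter the sections by their successive orders of vanishing $i_1,\dots,i_{w-1}$ along these hypersurfaces. Each graded piece embeds in the space of sections on $\Gamma$ of this bundle, twisted by $-\sum i_lb_lQ'$. It is zero unless $\sum i_lb_l\leq2k$, and its dimension is at most the rank times $2kQ'\cdot\Gamma+1$. Summing, and using $Q'\cdot\Gamma=Q'^w\prod b_l\lesssim\prod b_l$, we get the claim.

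(2) Blow up $\Sigma$, with exceptional divisor $E_\Sigma$. The section embeds $\cL^{-1}(\mu E_\Sigma)$ in the $j$-th tensor power of the cotangent bundle. By \eqref{eq:CP} and \cite{BDPP}, the class
\[
j(K_W+P)+\cL-(\mu-(w-1)j)E_\Sigma
\]
is pseudo-effective. Hence so is $2kQ'-(\mu-(w-1)j)E_\Sigma$, on the blow-up of $W_{\min}$. The claim follows from $Q'\lesssim\Qb$.
\end{proof}

\subsection{The determinant}
Let $Z^\circ\to W\times W$ be a principal bundle under a torus $T$, and let $\mathcal A$ be a line bundle on $W\times W$. Let $\cS\subset H^0(Z^\circ,\mathcal A)$ be a $T$-stable space of finite dimension $n$. Let $\cG$ be a finite set of automorphisms of $Z^\circ$ commuting with $T$.

\begin{lem}\label{lem:det}
Assume that, for some $z$, no non-zero element of $\cS$ vanishes to order greater than $\sigma$ on $\cG z$. Assume that a subspace of dimension at least $n/2$ vanishes to order $\mu$ on $\cG\Delta$, for some subset $\Delta\subset Z^\circ$. Then there is a non-zero section of
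\[
\Omega_{W\times W}^{\otimes j}\otimes g_1^*\mathcal A\otimes\dots\otimes g_n^*\mathcal A\otimes\cL_\chi,\qquad j\leq n\sigma,\quad g_i\in\cG,
\]
which vanishes to order at least $n(\mu-\sigma)/2$ on the image of $\Delta$. Here $\cL_\chi$ is the line bundle attached to the sum $\chi$ of the weights of $\cS$.
\end{lem}

\begin{proof}
Let $J$ be the direct sum of the bundles of $\sigma$-jets of the $g^*\mathcal A$ on $Z^\circ$, for $g\in\cG$. Each $\phi\in\cS$ gives a section of $J$, formed by the jets of the $g^*\phi$. The exterior product of the sections given by a basis of $\cS$ is a $T$-eigensection of $\bigwedge^nJ$, of weight $\chi$. It is non-zero at $z$. Choosing the basis adapted to the given subspace, we see that it vanishes to order $n(\mu-\sigma)/2$ on $\Delta$.

The bundle $\Omega_{Z^\circ}$ is an equivariant extension of a trivial bundle by $\Omega_{W\times W}$. So $\bigwedge^nJ$ has an equivariant filtration whose quotients are direct summands of bundles $\Omega_{W\times W}^{\otimes j}\otimes\bigotimes g_i^*\mathcal A$ with $j\leq n\sigma$. Take the smallest step of the filtration that contains our section, and project to its quotient. The result descends to $W\times W$ after twisting by $\cL_\chi$.
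\end{proof}

\section{There is no thin fibration}\label{sec:thin}

Suppose there is one. Among the invariant fibrations whose fibers lie in its fibers, choose $X\dasharrow Y'$, with fiber $W$, so as to minimize first $\theta=v(W)/w$ and then $w=\dim W$. By Lemma~\ref{lem:W0}, $0<\theta<1$. If $V\subsetneq W$ is the fiber of an invariant fibration, then $v(V)\geq\theta\dim V+1/w$. So
\begin{equation}\label{eq:stable}
\Qb^{\dim V}\cdot V\gtrsim t^{1/w}.
\end{equation}

\step{Step 0.-- The model.} The fibration factors rationally through $Y$. Blow up $Y$ and $X$ equivariantly so that all maps are morphisms. On the new $Y$, some line bundle $R_1=cR-E_1$, with $E_1\geq 0$ exceptional, is invariant and ample over $A$. Repeat the construction of Section~\ref{par:mmp} with $R+R_1$ and the pull-backs of $H$ and $L$, and let $M_1$ be the result. By the negativity lemma, $M_1-M-(2d+2)R_1$ and $M+(2d+2)cR-M_1$ are effective. As $R_1$ and $M-R$ are nef on $F_G$, replacing $M$ by $M_1$ does not change $v(V)$ for any $V$ through a generic point. Property \eqref{eq:small} persists. So we may assume that Section~\ref{sec:jets} applies to $W$.

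\step{Step 1.-- Small line bundles.} Let $\delta=f^*-\Id$ act on $\Pic(X)$, and set $\ell_i=\delta^{s-2+i}H$ for $i\geq1$. We may assume that $f$ is unipotent on $\NS(X)_\Q$ and on $\Pic^0(X)$, so $\ell_i$ is torsion for large $i$. On $W$, the classes $\ell_2$ and $N\ell_1$ are positive multiples of $L$, and $\ell_i\equiv0$ for $i\geq3$.

A divisor $D\subset\hat W$ is {\bf small} if $v(D)<v(W)$. In that case $\Qb^{w-1}\cdot D=O(t^{\theta-1})$. Otherwise $\Qb^{w-1}\cdot D\gtrsim t^\theta$, uniformly in $D$. Note that $\theta$ and $1-\theta$ are at least $1/w$. A line bundle is {\bf negligible} if a positive multiple has a rational section whose zeros and poles dominating $Y'$ are periodic on $X$ and cut small divisors on $\hat W$. By \eqref{eq:vert}, $\ell_1$ is not negligible. Let $\rho\geq1$ be the least integer such that $\ell_{\rho+1}$ is negligible. After multiplying all $\ell_i$ by an integer, $\ell_{\rho+1}$ itself has such a section; call it $z_{\rho+1}$. Set
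\[
q=t^{1/(2w\rho)},\qquad m_r=q^{r/(w+r)}\quad(0\leq r\leq\rho).
\]
By \eqref{eq:small}, the classes $\Qb\pm q\ell_i$ are nef on $\hat W$ for large $t$.

\step{Step 2.-- Torus bundles over $W$.} Consider the bundle of tuples $(z_i)_{\rho-r<i\leq\rho}$ of non-zero vectors $z_i\in\ell_i$. It is principal under $T=(\C^*)^r$. Since $f^*\ell_i=\ell_i\otimes\ell_{i+1}$, the map $f$ lifts to a birational map $g$, with $g^*z_i=z_iz_{i+1}$. Let $Z_r\to\hat W$ be the compactification with fiber $(\bbP^1)^r$, and let $\xi_i=\{z_i=0\}+\{z_i=\infty\}$. The class $\xi_i$ restricts to $\pm\ell_i$ on its two components, so $\Qb+q\xi_i$ is nef. Thus
\[
\Theta_r=(\rho+1)\Qb+q\sum\xi_i
\]
is nef, and its volume is $\asymp q^r=m_r^{w+r}$.

We have $g^*\Theta_r\lesssim\Theta_r$. Indeed, $g^*\xi_i\leq\xi_i+\xi_{i+1}$, where $\xi_{\rho+1}$ is the sum of the zeros and the poles of $z_{\rho+1}$, on a blow-up that separates them. The class $\Qb+q\xi_{\rho+1}$ is nef, and its $\Qb$-degree is bounded, because these divisors are small. So it is $\lesssim\Qb$, by Siu's inequality \cite[Theorem~2.2.15]{La}.

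Let $V$ be the fiber of a fibration which is invariant under $g$ and $T$. Its image $V_0$ in the base is a point or the fiber of an invariant fibration. The characters of $T$ that are trivial on the stabilizer of $V$ form a $\delta$-stable lattice $\mathcal X$. As $\delta$ acts on characters by a single Jordan block, $\mathcal X_\Q$ is spanned by the last $\mathrm{rk}\,\mathcal X$ coordinates. For $\chi\in\mathcal X$, there is a rational section $\psi_\chi$ of the corresponding line bundle such that $z^\chi/\psi_\chi$ is constant along the fibers $V$. It is unique up to functions that are constant along the $V_0$. Moreover,
\begin{equation}\label{eq:periodic}
\text{the zeros and poles of $\psi_\chi$ which are horizontal for $V_0$ are periodic.}
\end{equation}
Indeed, as $\chi$ varies they form a finite set, and $f^*$ maps each of them to another one or to a periodic divisor coming from $z_{\rho+1}$.

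{\sl We claim that $\varepsilon(\Theta_r)\asymp\tau(\Theta_r)\asymp m_r$.} If not, Lemma~\ref{lem:fibration} gives, for arbitrarily large $t$, such a fiber $V\neq Z_r$ with $\dim V>0$ and
\[
\deg V\lesssim m_r^{\dim V}\leq t^{1/(2w)}.
\]
The degree of $V$ is at least the $\Qb$-degree of $V_0$ times $q^{\dim V-\dim V_0}$. So $V_0$ is not a point, and by \eqref{eq:stable} it is equal to $W$. Then $\mathcal X\neq0$, and $V$ maps onto a component $V'$ of a hypersurface $\{z_\rho^b=\psi\}\subset Z_1$. Each zero or pole $D$ of $\psi$ on $\hat W$ is dominated by a component of $V'\cap\xi_\rho$. Hence $\Qb^{w-1}\cdot D\leq\deg V'\leq\deg V$, and $D$ is small. With \eqref{eq:periodic}, this shows that $\ell_\rho$ is negligible, a contradiction.

\step{Step 3.-- The torus bundle over $W\times W$.} Perform the same construction, with $r=\rho$, over $X\times_{Y'}X$. Use the map $f\times f$, the bundles $p_2^*\ell_i-p_1^*\ell_i$ and the class $p_1^*\Qb+p_2^*\Qb$. We get $Z\to\hat W\times\hat W$, and a nef class $\Theta$ of volume $\asymp q^\rho$ with $g^*\Theta\lesssim\Theta$. Write $m=m_\rho$. {\sl We claim that $\tau=\tau(\Theta)$ is $o(m)$.}

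If $\tau\leq C_1\varepsilon(\Theta)$, then $\tau\lesssim q^{\rho/(2w+\rho)}$. Otherwise, take $V$ from Lemma~\ref{lem:fibration}. Let $r=\mathrm{rk}\,\mathcal X$, and let $u$ be the dimension of the image of $V$ in one of the two factors $W$. The variety $V$ is the preimage of a subvariety $\bar V$ of the bundle defined by the last $r$ coordinates. The slice of $\bar V$ over a point of that factor is a subvariety of $Z_r$ through a generic point; let $c$ be its codimension. Then $\codim V=c+w-u$. By Step~2 and \eqref{eq:minima}, $\deg V\gtrsim q^{\rho-r}m_r^{w+r-c}=q^\rho m_r^{-c}$. Therefore
\[
\tau^{c+w-u}\lesssim m_r^{\,c}.
\]
This proves the claim, unless $r=\rho$ and $V_0$ dominates both factors.

We exclude this case. Let $\mathcal W\to B$ be a morphism of systems that represents the fibration of $X\times_{Y'}X$ by the $V_0$. Since $\mathcal X$ has finite index, \eqref{eq:periodic} shows that a multiple of $p_2^*\ell_1-p_1^*\ell_1$ is represented by vertical and periodic divisors. Apply $N$, use \eqref{eq:vert}, and restrict over a generic point of $Y'$. We find that $p_2^*L-p_1^*L$ is the pull-back of a class $\beta$ on the corresponding fiber of $B\to Y'$. As $V_0$ dominates both factors, the fibers of $p_1$ and of $p_2$ map onto this fiber. So $\beta$ and $-\beta$ are nef. Hence $L\equiv0$ on $W$, which contradicts Lemma~\ref{lem:W0}.

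\step{Step 4.-- The contradiction.} Fix $t$ large, and then $k$ large and divisible. View $\cS=H^0(Z,k\Theta)$ as a space of sections of $\mathcal A=k(\rho+1)(p_1^*Q^\sharp+p_2^*Q^\sharp)$ on the torus bundle $Z^\circ\to W\times W$. Its dimension is $n\asymp q^\rho k^{2w+\rho}$, and its weights lie in $[-kq,kq]^\rho$.

The diagonal has a canonical lift $\Delta\subset Z^\circ$, whose conormal bundle is an extension of $\cO^\rho$ by $\Omega_W$. Let $\mu=\lfloor\eta mk\rfloor$, for a small constant $\eta>0$. Since $m\leq t^{1-\theta}$, Lemma~\ref{lem:tensors}(1) shows that vanishing to order $\mu$ along $\Delta$ imposes
\[
\lesssim\mu^{w+\rho}k^w\lesssim\eta^{w+\rho}\,n
\]
conditions. Choose $\eta$ so that there are at most $n/2$ of them.

Apply Lemma~\ref{lem:det} with $\cG=\{\Id\}$ and $\sigma=\lceil k\tau\rceil$, and restrict to $\{x\}\times W$ for a generic point $x$. We get a non-zero section of $\Omega_W^{\otimes j}\otimes\cL$, with $j\leq n\sigma$, that vanishes to order $n(\mu-\sigma)/2$ at $x$. Here $\cL\lesssim nkQ^\sharp$, because $\pm q\ell_i\preceq Q^\sharp$. By Lemma~\ref{lem:tensors}(2), and Step~2 with $r=0$, we obtain $\mu\lesssim\sigma+k$. That is, $m\lesssim\tau+1$. Since $m\to\infty$ and $\tau=o(m)$, this is absurd.

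\section{The graphs of the iterates}\label{sec:end}

By Proposition~\ref{pro:numerics} and Section~\ref{sec:thin}, we now have $s=2$, $A$ is admissible, and $v(X)=d$. We use Section~\ref{sec:jets} with $W=X$ and $\theta=1$. Since $H_n=H+nNH+n^2L/2$, Property \eqref{eq:small} gives
\begin{equation}\label{eq:long}
(f^n)^*\Qb\lesssim\Qb\quad\text{and}\quad(f^n)^*Q^\sharp\lesssim Q^\sharp,\quad\text{uniformly for }|n|\leq3t.
\end{equation}

\step{Step 1.-- Orbits in $X$.} As there is no thin fibration, the fibers of invariant fibrations have $\Qb$-degree $\gtrsim1$. Lemma~\ref{lem:fibration} then gives $\tau(\Qb)\lesssim1$, and \eqref{eq:minima} gives $\varepsilon(\Qb)\gtrsim1$. The orbit of a generic point $x$ is Zariski dense, so no proper subvariety through $x$ is periodic. Lemma~\ref{lem:zero} yields
\begin{equation}\label{eq:orbit}
\tau\big(\Qb;\{f^l(x):|l|\leq t\}\big)\lesssim t^{-1/d}.
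\end{equation}

\step{Step 2.-- Orbits in $X\times X\times\bbP^1$.} Choose $\zeta\in\C$ transcendental over $k_0$; genericity now refers to the algebraic closure of $k_0(\zeta)$. Let $\Z^2$ act on $Z=\hat X\times\hat X\times\bbP^1$ by
\[
g_{ij}(x,y,u)=(f^i(x),f^j(y),\zeta^{j-i}u).
\]
Let $z=(x,y,u)$ be generic. {\sl If $(i,j)\neq0$, the Zariski closure of the $g_{ij}$-orbit of $z$ has dimension at least $d+1$.}

Its image in $X\times X$ dominates a factor. Suppose $i\neq j$. Take an equation of the orbit with coefficients in $k_0(x,y,u)[\zeta]$, and expand it in powers of the last coordinate. At the $n$-th point of the orbit, for large $|n|$, the terms involve disjoint sets of powers of $\zeta$. So each of them vanishes. Hence the closure is a union of $\bbP^1$-fibers, which proves the claim.

Suppose $i=j$, and that the image has dimension $d$. By \cite{AC}, the generic orbit closures of $f^i\times f^i$ are the fibers of an invariant rational map $\Psi\colon X\times X\dasharrow B$, with $\dim B=d$. They dominate the second factor, so $\Psi_y=\Psi(\cdot,y)$ is generically finite. The pull-back by $\Psi_y$ of an ample class is thus big, and independent of the generic point $y$. It is invariant, because $\Psi_{f^i(y)}\circ f^i=\Psi_y$. This contradicts $s>0$.

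Set $\Theta=p_1^*\Qb+p_2^*\Qb+\cO_{\bbP^1}(1)$ and $\cG=\{g_{ij}:|i|,|j|\leq t\}$. The volume and the Seshadri constant of $\Theta$ are $\asymp1$. Let $\tau=\tau(\Theta;\cG z)$, and let $V$ be given by Lemma~\ref{lem:zero}, which applies by \eqref{eq:long}. The stabilizer of $V$ in $\Z^2$ does not have rank $2$, since the orbit of $z$ under a subgroup of finite index is Zariski dense. If it has rank $1$, then $\codim V\leq d$ and there are $\gtrsim t$ translates, so $\tau\lesssim t^{-1/d}$. If it is trivial, there are $\gtrsim t^2$ translates, and $\codim V\leq2d+1$. In all cases,
\begin{equation}\label{eq:tau}
\tau\lesssim t^{-2/(2d+1)}.
\end{equation}

\step{Step 3.-- The contradiction.} Fix $t$ large, and then $k$ large and divisible. View $\cS=H^0(Z,k\Theta)$, of dimension $n\asymp k^{2d+1}$, as a space of sections of $\mathcal A=k(p_1^*Q^\sharp+p_2^*Q^\sharp)$ on $Z^\circ=X\times X\times\C^*$. Consider the lifted graphs
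\[
\Delta_l=\{(x,f^l(x),\zeta^l):x\in X\}.
\]
They satisfy $g_{ij}\Delta_l=\Delta_{l+j-i}$, and their conormal bundles are isomorphic to $\Omega_X\oplus\cO$. Let $\mu=\lfloor\eta kt^{-1/(d+1)}\rfloor$. By \eqref{eq:long} and Lemma~\ref{lem:tensors}(1), vanishing to order $\mu$ along all $\Delta_l$ with $|l|\leq3t$ imposes
\[
\lesssim t\,\mu^{d+1}k^d\lesssim\eta^{d+1}n
\]
conditions. For a small constant $\eta>0$, there are at most $n/2$ of them.

Apply Lemma~\ref{lem:det} with $\Delta=\bigcup_{|l|\leq t}\Delta_l$ and $\sigma=\lceil k\tau\rceil$, and restrict to $\{x\}\times X$ for a generic point $x$. We get a non-zero section of $\Omega_X^{\otimes j}\otimes\cL$, with $j\leq n\sigma$ and $\cL\lesssim nkQ^\sharp$. It vanishes to order $n(\mu-\sigma)/2$ at all the points $f^l(x)$, $|l|\leq t$. By Lemma~\ref{lem:tensors}(2) and \eqref{eq:orbit}, $\mu\lesssim\sigma+kt^{-1/d}$. With \eqref{eq:tau}, this gives
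\[
t^{-1/(d+1)}\lesssim t^{-2/(2d+1)},
\]
which is false for large $t$. So there is no counterexample, and Theorem~\ref{C} is proved. \qed

\end{document}
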